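# Maximal $L^q$-Regularity of Degenerate Elliptic Operators with Drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** Elliptic operators of second order satisfy the Calderón–Zygmund estimate in $L^q$, and Rothschild and Stein proved its analogue for Hörmander's sums of squares. We show that such an estimate holds for every second order operator with smooth non-negative characteristic form and an arbitrary drift, for all $1<q<\infty$, up to a remainder of arbitrarily small positive order. For coefficients of class $C^\tau$, $\tau>2$, the remainder has the order $4/(\tau+2)$, which is optimal. As an application we characterize the operators which gain $s$ derivatives in $L^q$ by a metric condition. The main difficulty is that neither a parametrix nor a nilpotent model is available.

## 1 Introduction

The $L^q$-regularity theory of elliptic operators is well developed, even for non-smooth coefficients. A convenient framework is the symbol-class $C^\tau S^m_{1,0}$, defined by
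$$\|\partial_\xi^\alpha p(\cdot,\xi)\|_{C^\tau}\le C_\alpha\langle\xi\rangle^{m-|\alpha|}.$$
Motivated by regularity theory, Abels and Pfeuffer [1] carried the commutator characterization of Beals [3] and Ueberberg [24] over to such classes, and they used it in [2] to study inverses. Regularity results obtained in this way presuppose ellipticity. In this paper we determine what remains true without ellipticity for the operators
$$L=A_a+b\cdot\nabla,\qquad A_au:=-\operatorname{div}(a\nabla u),\tag{1.1}$$
on $\mathbb R^n$. Here $a(x)\ge0$ is a real symmetric matrix and the drift $b$ is a real vector field. For smooth real coefficients, every second order operator with non-negative characteristic form has this shape up to a term of order zero. This includes parabolic and kinetic operators.

In 1967 Hörmander [15] proved the hypoellipticity of sums of squares with drift under the bracket condition. Kohn [17] and Oleinik and Radkevich [22] gave proofs by commutator estimates, the latter for general $a$. These proofs do not yield optimal exponents. Rothschild and Stein [23] obtained maximal $L^q$-estimates for Hörmander's operators; see Bramanti and Zhu [4] for non-smooth perturbations. However, a smooth $a\ge0$ need not be a sum of squares of smooth vector fields.

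For general $a$ and $b=0$, Fefferman and Phong [11] characterized subellipticity in $L^2$, and Fefferman and Sánchez-Calle [12] estimated the fundamental solution in the subelliptic case. The comparison of two operators in $L^2$ by means of their symbols is the subject of Fefferman's SAK principle [8], cf. Hérau [14], Maniccia and Mughetti [19], [20] and Mustapha [21]. We know of no maximal estimate, for any $q$, which allows a general $a$ together with a general drift.

**Definition 1.1.** i) A real symmetric matrix function $c$ is *dominated* by $a$ if $|c(x)\xi\cdot\xi|\le a(x)\xi\cdot\xi$ for all $x,\xi$.

ii) The distance $d_{a,b}(x,y)$ is the infimum of all $\varrho>0$ for which there is a Lipschitz curve $\gamma:[0,1]\to\mathbb R^n$ from $x$ to $y$ satisfying, almost everywhere and for all $\xi$,
$$(\dot\gamma\cdot\xi)^2\le\varrho^2\,a(\gamma)\xi\cdot\xi+\varrho^4\,(b(\gamma)\cdot\xi)^2 .$$

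**Example 1.2.** If $a=\sum X_j\otimes X_j$, then $X_j\otimes X_j$ and $X_j\otimes X_k+X_k\otimes X_j$, $j\ne k$, are dominated by $a$. For Kolmogorov's operator $-\partial_1^2+x_1\partial_2$ the distance $d_{a,b}(0,x)$ is comparable to $|x_1|+|x_2|^{1/3}$.

Our aim is to prove the following three results. Let $1<q<\infty$ and let $c$ be dominated by $a$.

**Smooth coefficients (Theorem 4.6).** If $a,b,c\in C_b^\infty$, then for every $\varepsilon>0$
$$\|A_cu\|_{q}+\|b\cdot\nabla u\|_q\le C\big(\|Lu\|_q+\|u\|_{H^\varepsilon_q}\big).\tag{1.2}$$
No bracket condition and no relation between $a$ and $b$ is assumed. The estimate fails in general for $\varepsilon=0$.

**Hölder coefficients (Theorem 4.7).** If $a,c\in C^\tau$ and $b\in C^{\tau/2-1}$ with $\tau>2$, then
$$\|A_cu\|_{q}+\|b\cdot\nabla u\|_q\le C\big(\|Lu\|_q+\|u\|_q^{1-\theta}\|u\|_{H^2_q}^{\theta}\big)\tag{1.3}$$
with $\theta=2/(\tau+2)$. No smaller $\theta$ is possible if $n\ge2$. We obtain the remainder only in this multiplicative form, not as the norm of $H^{2\theta}_q$.

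**Characterization of subellipticity (Theorem 5.2).** Let $a,b\in C_b^\infty$, let $a$ be uniformly positive outside a compact set, and let $0<s\le2$. Then
$$\|u\|_{H^s_q}\le C\big(\|Lu\|_q+\|u\|_q\big)\tag{1.4}$$
holds if and only if
$$d_{a,b}(x,y)\le C|x-y|^{s/2}\quad\text{for small }|x-y|.\tag{1.5}$$
For $q=2$ and $b=0$ this is essentially the theorem of [11], which enters the proof. We claim no priority for the case $q=2$ of this last result, which belongs to the programme surveyed in [8].

The proof of (1.2) uses no kernel estimates. In Section 2 we reduce it, by the maximum principle and interpolation, to an $L^2$-bound for the semigroup at a single time scale. Section 3 contains the required facts on pseudodifferential operators. After conjugation with the flow of $b$, the $L^2$-bound becomes an interior estimate for a parabolic equation which is almost polynomial in time.

This interior estimate is proved in the first three subsections of Section 4. The decomposition of phase space and the induction on the number of variables are ideas of Fefferman and Phong [9], [10]. On the final pieces we use the commutator method of [17], [22]. Its non-optimal exponents do no harm at a single scale. The rest of Section 4 contains the proofs of (1.2) and (1.3). Section 5 is devoted to the characterization.

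## 2 Preliminaries

### 2.1 Notation and Function Spaces

We write $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, $D=-i\partial$ and $\Lambda^s=\langle D_x\rangle^s$. The norm of $L^q$ is $\|\cdot\|_q$, and $\|u\|_{H^s_q}=\|\Lambda^su\|_q$. Norms and scalar products without index are those of $L^2$. The Schwartz space is $\mathcal S$, and $C_b^\infty$ consists of the smooth functions with bounded derivatives of all orders. For $\tau=l+s$ with $l\in\mathbb N_0$ and $0<s\le1$ we set $C^\tau=C^{l,s}(\mathbb R^n)$.

A function $e\ge0$ on $\mathbb R^m$ satisfies Glaeser's inequality
$$|\nabla e|^2\le2\|\nabla^2e\|_\infty\,e.\tag{2.1}$$
On a product of balls, bounds for a function and for its derivatives of order $M$ give bounds for the intermediate derivatives. We refer to this as interpolation of derivatives.

### 2.2 Positive Contraction Semigroups

We call an operator $T$ in $L^2(\mathbb R^n)$ *Markovian* if it maps $\mathcal S$ to $\mathcal S$ and $-T$ generates a strongly continuous, positivity preserving semigroup with $\|e^{-tT}v\|_r\le e^{-t}\|v\|_r$ for all $1\le r\le\infty$.

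By subordination, $\Lambda^s$ is Markovian for $0<s\le2$. If $a,b,a_0\in C_b^\infty$ are real, $a$ is uniformly positive, $a_0\ge1$ and $a_0-\operatorname{div}b\ge1$, then $A_a+b\cdot\nabla+a_0$ is Markovian by the maximum principle. By Trotter's formula we may add $\Lambda^\varepsilon$, $0<\varepsilon\le1$. These elliptic operators are isomorphisms $H^2_r\to L^r$ for $1<r<\infty$, and the domain of their $m$-th power in $L^2$ is $H_2^{2m}$.

For $k\in C_c^\infty(0,\infty)$ let $\hat k(z)=\int k(t)e^{-tz}dt$ and $\hat k(T)=\int k(t)e^{-tT}dt$. Products of such functions correspond to convolutions, and $z\hat k(z)=\widehat{k'}(z)$.

**Lemma 2.1.** *Let $T$ be Markovian, $1<r<\infty$ and $\int k=0$. Then for all $s>0$*
$$\Big\|\Big(\sum_{j\in\mathbb Z}|\hat k(2^jsT)v|^2\Big)^{1/2}\Big\|_r\le C_{k,r}\|v\|_r .$$

*Proof.* For a positive contraction semigroup on $L^r$, the norm of $\hat k_1(T)$ is at most the norm of convolution with $k_1$ on $L^r(\mathbb R)$. This is the transference theorem of Coifman and Weiss [5], see also [13]. By Mikhlin's theorem the latter norm is uniformly bounded for all finite sums $\hat k_1(z)=\sum\pm\hat k(2^jsz)$. Khintchine's inequality gives the claim. ∎

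We fix $0\le\phi\in C_c^\infty(1,2)$, $\phi\ne0$, and set $G=\hat\phi$. The next proof interpolates rapid decay in $L^2$ against a crude bound in $L^r$, in the spirit of [7].

**Proposition 2.2.** *Let $T$ and $R$ be Markovian and let $R$ be selfadjoint. Assume that*
$$\|(sR)^NG(sT)\|_{\mathscr L(L^2)}\le C_N\quad\text{for all }s>0,\ N\in\mathbb N.\tag{2.2}$$
*Then $\|Ru\|_q\le C\|Tu\|_q$ for $1<q<\infty$ and $u\in\mathcal S$. The constant depends only on $q$, $\phi$ and the $C_N$.*

*Proof.* Choose $1<r<\infty$ and $0<\vartheta<1$ with $1/q=\vartheta/2+(1-\vartheta)/r$, and then $N\ge2/\vartheta$. Let $\Theta_m(z)=z^mG(z)^2$. For $m\ge1$ and $v\in\mathcal S$ we have $\|\Theta_m(sT)v\|\le Cse^{-s}\|Tv\|$ and
$$\int_\alpha^\infty\Theta_m(sT)v\,\frac{ds}s=\hat k(\alpha T)v,\qquad k(t)=t^{-1}(\phi*\phi)^{(m-1)}(t).$$
As $\alpha\to0$ this tends to $c_mv$, where $c_m=\int_0^\infty\Theta_m(s)\,ds/s>0$. The same holds for $R$.

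Let $w\in\mathcal S$. In $(Ru,w)=(u,Rw)$ we expand $u$ by means of $\Theta_2(sT)$ and $Rw$ by means of $\Theta_N(s'R)$. Substituting $s'=s/\kappa$, we get
$$(Ru,w)=\frac1{c_2c_N}\int_0^\infty(M_\kappa Tu,w)\,d\kappa,\qquad(M_\kappa v,w):=\int_0^\infty\big(\Theta_1(sT)v,\Theta_{N+1}(sR/\kappa)w\big)\frac{ds}s .$$
Write the last integral as an integral over $[1,2]$ of a sum over the points $2^js$. Lemma 2.1, for $T$ in $L^r$ and for $R$ in $L^{r'}$, gives $\|M_\kappa\|_{\mathscr L(L^r)}\le C$.

With $\Psi(z)=zG(z)$ the integrand also equals
$$\kappa^{-N}\big((sR)^NG(sT)\Psi(sT)v,\ \Theta_1(sR/\kappa)w\big).$$
Thus (2.2) and Lemma 2.1 give $\|M_\kappa\|_{\mathscr L(L^2)}\le C\kappa^{-N}$. By interpolation $\|M_\kappa\|_{\mathscr L(L^q)}\le C\kappa^{-2}$. The first argument also shows $\|M_\kappa\|_{\mathscr L(L^q)}\le C$. Integration in $\kappa$ finishes the proof. ∎

## 3 Pseudodifferential Operators

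### 3.1 Properties of the Weyl Calculus

We denote the Weyl quantization by $e^w$ and use the classes $S(m,g)$ of [16, Chapter 18].

**Theorem 3.1.** *Let $g$ be a slowly varying temperate metric with $h_g^2:=\sup g/g^\sigma\le1$, and let $m_1,m_2$ be slowly varying temperate weights.*

*i) If $e_j\in S(m_j,g)$, the symbol of $e_1^we_2^w$ has an expansion $e_1e_2+\frac1{2i}\{e_1,e_2\}+\dots$ in bidifferential expressions. The remainder after $M$ terms lies in $S(m_1m_2h_g^M,g)$.*

*ii) If $e\in S(1,g)$, then $e^w$ is bounded on $L^2$.*

*iii) (Fefferman–Phong inequality) If $0\le e\in S(h_g^{-2},g)$, then $e^w\ge-C$.*

*Parts i) and ii) also hold for symbols whose values are bounded operators between Hilbert spaces. All bounds depend only on the structure constants of the metric and the weights, and on finitely many seminorms.*

We refer to [16, Sections 18.5, 18.6] and, for the uniformity, to [6]. We also need Egorov's theorem, cf. [25, Chapter 11], in the following form.

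**Lemma 3.2.** *Let $E_s$, $0\le s\le1$, be a continuous path of real functions in a fixed bounded subset of $C_b^\infty(\mathbb R^{2m})$. Let $\Phi$ be the time-one map of its Hamiltonian flow and $0<h\le1$. There is a unitary operator $U$ such that $U^*e^w(x,hD)U=(e^U)^w(x,hD)$ for all $e\in C_b^\infty$, where for every $M$*
$$e^U=\sum_{j<M}h^{2j}e_j+h^{2M}r_M,\qquad e_0=e\circ\Phi,\qquad\operatorname{supp}e_j\subseteq\operatorname{supp}e_0 .$$
*The maps $e\mapsto e_j$ and $e\mapsto r_M$ are linear and continuous on $C_b^\infty$, uniformly in $h$ and $E$.*

*Proof.* Let $\Phi_s$ be the flow, $\partial_sU_s=-\frac ihE_s^wU_s$, $U_0=I$ and $U=U_1$. Differentiating $U_s^*(e\circ\Phi\circ\Phi_s^{-1})^wU_s$ gives
$$U^*e^wU=(e\circ\Phi)^w+h^2\int_0^1U_s^*w_s^wU_s\,ds .$$
Here $w_s$ has an expansion in powers of $h^2$ whose terms are differential operators applied to $e\circ\Phi\circ\Phi_s^{-1}$. Iteration produces the $e_j$ and a remainder which is $h^{M'}$ times integrals of the same form, with $M'$ as large as we like. By Duhamel's formula all iterated commutators of $U_s$ with $x_j$ and $hD_j$ are uniformly bounded. By Beals' characterization [3], each seminorm of the symbol of the remainder is therefore $O(h^{M'-C})$, with $C$ independent of $M'$. ∎

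### 3.2 Symbols with Two Parameters

From now on until the end of Subsection 4.4, the numbers $\hbar,\eta\in(0,1]$ and all points, sets and symbols may depend on an index from an arbitrary set. **All constants, radii and exponents are independent of this index.** We may split the index set into finitely many parts and treat them separately.

We fix $N,d\in\mathbb N$. For $0\le k\le n$ we write $x=(x',x'')$ and $\xi=(\xi',\xi'')$ with $x',\xi'\in\mathbb R^k$. We add a time variable $t$ and set
$$z=(z_0,\dots,z_k)=(t,x'),\qquad X''=(x'',\xi''),\qquad Y=(\xi',X'').$$
For open $\Omega\subseteq\mathbb R^{1+2n}$, let $S(\Omega)$ be the algebra of real functions all of whose derivatives are bounded on $\Omega$, uniformly in the index. Let $S=S(\mathbb R^{1+2n})$. On $L^2(\mathbb R^{1+n})$ we define
$$\operatorname{Op}(e)=e^w(t,x,\hbar D_{x'},\hbar\eta D_{x''}).$$
With $\{e,w\}:=\{e,w\}_{x',\xi'}+\eta\{e,w\}_{x'',\xi''}$ we have, in operator norm,
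$$\operatorname{Op}(e)\operatorname{Op}(w)=\operatorname{Op}\big(ew+\tfrac\hbar{2i}\{e,w\}\big)+O(\hbar^2)\quad\text{for }e,w\in S.\tag{3.1}$$
A product of such operators is $O(\hbar^\infty)$ if two of the symbols have disjoint supports.

Let $K_r$ denote the open $r$-neighbourhood of a set $K$. A *cutoff near $K$* is a $\chi\in S$ with $0\le\chi\le1$ and $\chi=1$ on some $K_r$. We write $\chi\prec\psi$ if $\psi$ is a cutoff near $\operatorname{supp}\chi$. To a pair of symbols $(p,f)$ we associate
$$P=\hbar^{-2}\operatorname{Op}(p),\qquad F=\hbar^{-2}\operatorname{Op}(f),\qquad H=\partial_t+P.$$

**Definition 3.3.** A pair $(p,f)\in S\times S$ is *regular on $K$* if for every cutoff $\psi$ near $K$ there is a cutoff $\chi$ near $K$ such that for all $u\in H^1(\mathbb R;L^2(\mathbb R^n))$
$$\|\operatorname{Op}(\chi)F^Nu\|\le C[u]_\psi,\qquad[u]_\psi:=\|u\|+\hbar^{-2N}\|\operatorname{Op}(\psi)Hu\|.\tag{3.2}$$

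**Remark 3.4.** In (3.2) we may replace $\chi$ by any $\chi'\prec\chi$. If $\psi'\prec\psi$, then $\operatorname{Op}(\psi')[H,\operatorname{Op}(\psi)]$ and $\operatorname{Op}(\psi')F^N\operatorname{Op}(1-\psi)$ are $O(\hbar^\infty)$. Hence $v=\operatorname{Op}(\psi)u$ satisfies
$$[v]_{\psi'}\le C[u]_\psi,\qquad\|\operatorname{Op}(\psi')F^N(u-v)\|\le C\|u\|.\tag{3.3}$$
It therefore suffices to consider cutoffs supported in a given $K_r$. In particular, regularity on $K$ depends only on the restriction of $(p,f)$ to $K_r$.

**Definition 3.5.** A pair $(p,f)\in S\times S$ is *of level $k$ on $\Omega$* if $\eta^d\le C\hbar^2$ and the following conditions hold on $\Omega$:

i) $|f|\le Cp_+$, where $p_+:=p+C_0\hbar^2\ge0$ for some constant $C_0\ge 0$.

ii) $\partial_{z_j}^dp$ and $\partial_{z_j}^df$ belong to $\hbar^2S(\Omega)$ for $0\le j\le k$.

iii) For $1\le j\le k$ the function $\xi_j$ belongs to the ideal of $S(\Omega)$ generated by $\hbar$, $\xi_1,\dots,\xi_{j-1}$ and the functions $\partial_t^{\alpha_0}\partial_{x_1}^{\alpha_1}\cdots\partial_{x_{j-1}}^{\alpha_{j-1}}\partial_{\xi_j}p$.

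Condition iii) is empty for $k=0$. In general it implies that $\xi'$ is bounded on $\Omega$.

## 4 Maximal Regularity of Degenerate Elliptic Operators

We first show that every pair of level $k$ is regular. The necessary tools are developed in the next two subsections.

### 4.1 Localization in Phase Space

Let $\rho=\rho(Y)$ be a continuous positive function with
$$\rho^2\ge\hbar,\qquad\rho(Y_2)\le C\big(\rho(Y_1)+|\xi_2'-\xi_1'|^{1/2}+|X_2''-X_1''|\big).\tag{4.1}$$
Then $g=|dz|^2+\rho^{-4}|d\xi'|^2+\rho^{-2}|dX''|^2$ is slowly varying. For fixed $t$, its dual with respect to the symplectic form belonging to $\operatorname{Op}$ is
$$g^\sigma=\hbar^{-2}\big(\rho^4|dx'|^2+|d\xi'|^2+\eta^{-2}\rho^2|dX''|^2\big)\ge\hbar^{-2}|d\xi'|^2+\hbar^{-1}|dX''|^2 .$$
Thus $h_g\le\hbar/\rho^2\le1$, and (4.1) shows that $\rho$ and $g$ are temperate. So Theorem 3.1 applies. In the definition of $S(m,g)$ we include the $t$-derivatives.

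For a point $W=(z_W,\xi'_W,X''_W)$ let $\rho_W$ be the value of $\rho$ at $W$, and let $U_W(r)$ be the $g_W$-ball of radius $r$ around $W$. By rescaling a fixed bump function we get $0\le\theta_{W,r}\le1$, equal to $1$ on $U_W(r)$ and supported in $U_W(2r)$. We set
$$T_W(z,\xi',X'')=(z_W+z,\ \rho_W^2\xi',\ X''_W+\rho_WX''),\qquad W^*=T_W^{-1}W,\qquad\hbar_W=\hbar/\rho_W^2 .$$
Fix $r_1$ so small that $\rho$ is comparable to $\rho_W$ on $U_W(2r_1)$. For real $p,f\in S(\rho^4,g)$ we define the *rescaled pairs*
$$(p_W,f_W)=\rho_W^{-4}\,(\theta_{W,r_1}p,\ \theta_{W,r_1}f)\circ T_W\in S\times S,$$
with parameters $\hbar_W,\eta$. The point $W$ becomes part of the index. The map $T_W$ is implemented by a unitary translation, dilation and modulation. Under this unitary map the operators of the rescaled pair become $F_W=\hbar^{-2}\operatorname{Op}(\theta_{W,r_1}f)$ and $H_W=\partial_t+\hbar^{-2}\operatorname{Op}(\theta_{W,r_1}p)$.

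**Lemma 4.1.** *Assume that the rescaled pairs with $W\in K$ are regular at $W^*$. Let $\chi,\psi\in S(1,g)$ with $\operatorname{supp}\chi\subseteq K$, and let $\psi=1$ on $U_W(r_0)$ for some $r_0>0$ and all $W\in K$. Then*
$$\|\operatorname{Op}(\chi)F^Nu\|\le C\|u\|+C\sup_{W\in K}\big(\hbar_W^{-2N}\|\operatorname{Op}(\psi)Hu\|\big).\tag{4.2}$$
*If $\rho$ is bounded and the assumption holds for all $W$ in some $K_r$, then $(p,f)$ is regular on $K$.*

*Proof.* Let $0<4r\le\min(r_0,r_1)$. By assumption there is an $r'<r/2$ with
$$\|\operatorname{Op}(\theta_{W,r'})F_W^Nv\|\le C\|v\|+C\hbar_W^{-2N}\|\operatorname{Op}(\theta_{W,r})H_Wv\|.\tag{4.3}$$
Since $g$ is slowly varying, there are points $W_\nu\in K$ such that the balls $U_\nu(r'/2)$ cover $K$ and the balls $U_\nu(4r)$ have bounded overlap. Write $\chi=\sum\chi_\nu$ with $\chi_\nu$ bounded in $S(1,g)$ and supported in $U_\nu(r')$. Let $\Gamma^1_\nu,\Gamma^2_\nu,\Gamma^3_\nu,\Gamma$ be the operators with the symbols $\theta_{\nu,r'},\theta_{\nu,r},\theta_{\nu,2r},\psi$. We consider
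$$\big(\Gamma^1_\nu F_\nu^N\Gamma^3_\nu\Gamma-\Gamma^1_\nu F^N\big)_\nu,\qquad\big(\hbar_\nu^{-2N}\Gamma^2_\nu(H_\nu\Gamma^3_\nu\Gamma-\Gamma^3_\nu\Gamma H)\big)_\nu,$$
$$\operatorname{Op}(\chi)F^N-\sum_\nu\operatorname{Op}(\chi_\nu)\Gamma^1_\nu F^N .$$
In the second expression $\partial_t$ cancels. A bounded family of symbols defines a diagonal symbol with values in $\mathscr L(\ell^2)$. If the supports have bounded overlap, it also defines a column or a row. So all three expressions are sums of products of operators with symbols in classes $S((\rho^2/\hbar)^M,g)$.

All terms of their asymptotic expansions vanish, because $\theta_{\nu,r_1}=\theta_{\nu,2r}=\psi=1$ on $U_\nu(2r)$ and $\theta_{\nu,r'}=1$ on $U_\nu(r')$. By Theorem 3.1 the first two are bounded from $L^2$ to $\ell^2(L^2)$, and the third is bounded on $L^2$. The column $(\Gamma_\nu^3)$ and the row $(\operatorname{Op}(\chi_\nu))$ are bounded as well. We apply (4.3) to $v=\Gamma^3_\nu\Gamma u$, square and sum over $\nu$. This gives (4.2).

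If $\rho$ is bounded, then $S\subseteq S(1,g)$, $\hbar_W\ge\hbar/C$, and $U_W(r)$ has Euclidean diameter at most $Cr$. The last claim follows. ∎

### 4.2 Iterated Commutators

Suppose that $p\in S$ and $p_+=p+C_0\hbar^2\ge0$ everywhere. By the Fefferman–Phong inequality we can choose $C_1$ with
$$\|u\|_E^2:=(Pu,u)+C_1\|u\|^2\ge\|u\|^2 .$$
We also set $\|u\|_H=\|Hu\|+\|u\|$. The same inequality and (3.1) give
$$\|\operatorname{Op}(e)u\|\le C\hbar\|u\|_E\quad\text{if }e\in S,\ e^2\le Cp_+ .\tag{4.4}$$
By (2.1) this applies to the first derivatives of $p$ and to $\{p,w\}$ for $w\in S$. Hence $M=\operatorname{Op}(w)$ satisfies
$$\|[H,M]u\|+\|[H,M]^*u\|\le C\|u\|_E.\tag{4.5}$$
Since $\operatorname{Re}(Hu,u)=(Pu,u)$ and $\partial_t=H-P$, we obtain
$$\|u\|_E^2\le C\|u\|_H\|u\|,\qquad\|Mu\|_H\le C\|u\|_H,\qquad|(\partial_tu,v)|\le C\|u\|_H\|v\|_E.\tag{4.6}$$
We call $w\in S$ a *multiplier* if $\|\operatorname{Op}(w)u\|\le C\hbar^\delta\|u\|_H$ for some $0<\delta\le1$. By (3.1) and (4.4) the multipliers form an ideal which contains $\hbar$, $p$ and the first derivatives of $p$.

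**Lemma 4.2.** *If some cutoff $\chi_0$ near $K$ is a multiplier, then $(p,f)$ is regular on $K$ for every $f\in S$.*

*Proof.* Given $\psi$ and $u$, let $v=\operatorname{Op}(\psi)u$ and $\mathcal R=\hbar^{2N}[u]_\psi$. Let $\chi_1\prec\chi_2\prec\chi_3\prec\chi_4$ be cutoffs near $K$ with $\chi_4\prec\psi$ and $\chi_4\prec\chi_0$. We use the same letters for the operators. By (3.3) we have $\|\chi_jHv\|\le C\mathcal R$ for $1\le j\le4$. The assumption and (4.5) yield
$$\|\chi_1v\|\le C\hbar^\delta\|\chi_2v\|_H+C\mathcal R,\qquad\|\chi_2v\|_H\le C\|\chi_3v\|_E+C\mathcal R,$$
$$\|\chi_3v\|_E^2\le|(\chi_3Hv,\chi_3v)|+|([H,\chi_3]v,\chi_3v)|+C\|\chi_3v\|^2\le C(\mathcal R+\|\chi_4v\|)\|\chi_3v\|_E .$$
Thus $\|\chi_1v\|\le C\hbar^\delta\|\chi_4v\|+C\mathcal R$. We iterate this at least $2N/\delta$ times along a chain of cutoffs and get $\|\chi v\|\le C\mathcal R$ for some cutoff $\chi\prec\psi$ near $K$. For $\chi'\prec\chi$ it follows that
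$$\|\chi'F^Nv\|\le C\hbar^{-2N}\|\chi v\|+C\|v\|\le C[u]_\psi .$$
Now (3.3) gives the claim. ∎

From now on $\bar d:=(k+1)d$. Condition ii) of Definition 3.5 gives $\partial_z^\alpha p,\partial_z^\alpha f\in\hbar^2S(\Omega)$ for $|\alpha|\ge\bar d$.

**Lemma 4.3.** *Let $(p,f)$ be of level $k$ on a ball $\Omega$ with centre $W$. Assume that for some constant $\kappa>0$*
$$\hbar+|\xi'|+\sum_{|\alpha|<\bar d}\big(|\partial_z^\alpha p|+|\partial_z^\alpha\nabla_{X''}p|\big)\ge\kappa\quad\text{at }W.\tag{4.7}$$
*Then $(p,f)$ is regular at $W$.*

*Proof.* After multiplying $p$ by a cutoff and shrinking $\Omega$, we may assume $p_+\ge0$ everywhere.

Let $w$ be a multiplier with exponent $\delta$. We claim that $w'=\partial_tw$ and $w'=\{\partial_{\xi_j}p,w\}$ are multipliers. Let $X=\partial_t$ or $X=i\hbar^{-1}\operatorname{Op}(\partial_{\xi_j}p)$, respectively. Then $X$ is skew-symmetric and $|(Xu,v)|\le C\|u\|_H\|v\|_E$ by (4.4) and (4.6). For $M=\operatorname{Op}(w)$ we have $[X,M]=\operatorname{Op}(w')+O(\hbar)$, and (4.6) gives $\|Mu\|_E\le C\hbar^{\delta/2}\|u\|_H$. With $v=\operatorname{Op}(w')u$, so that $\|v\|_H\le C\|u\|_H$, we get
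$$\|v\|^2\le|(Mu,Xv)|+|(Xu,Mv)|+C\hbar\|u\|^2\le C\hbar^{\delta/2}\|u\|_H^2 .$$
This proves the claim.

Let $\mathcal I$ be the set of $w\in S(\Omega)$ such that $\zeta w$ is a multiplier for every $\zeta\in S$ supported in a smaller concentric ball. It is an ideal. By the claim and the Leibniz rule it is invariant under $\partial_t$ and $\{\partial_{\xi_j}p,\cdot\}$. Define
$$\mathcal D=\{e\in\mathcal I:\ \{e,\mathcal I\}\subseteq\mathcal I\}.$$
The Leibniz rule shows that $\mathcal D$ is an ideal which is invariant under $\partial_t$. By the Jacobi identity it is closed under brackets. It contains $\hbar$ and all $\partial_{\xi_j}p$.

We have $\partial_{x_i}=\{\xi_i,\cdot\}$ for $i\le k$. So condition iii) shows inductively that $\xi_1,\dots,\xi_k\in\mathcal D$. Hence $\mathcal I$ is invariant under $\partial_z$ and contains all functions occurring in (4.7). The sum of their squares is bounded below near $W$. Therefore some cutoff near $W$ is a multiplier, and Lemma 4.2 applies. ∎

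### 4.3 Reduction of the Number of Variables

**Theorem 4.4.** *If $(p,f)$ is of level $k$ on $K_r$ for some $r>0$, then it is regular on $K$.*

*Proof.* We use downward induction on $k$. If $k<n$, we assume the theorem for $k+1$.

Rescaling with a bounded $\rho$ preserves the level. Indeed, $p$, $f$ and $\hbar^2$ are all divided by $\rho_W^4$. In iii) the functions $\hbar$, $\xi_j$ and $\partial_z^\alpha\partial_{\xi_j}p$ are all divided by $\rho_W^2$, and the coefficients remain bounded with all derivatives. By Lemma 4.1 with $\rho=1$ we may thus assume that $K$ is a single point $W_0=(0,Y_0)$.

*Step 1: Decomposition.* Let $Z$ and $Z'$ be closed balls around $0$ and $Y_0$ such that the pair is of level $k$ near $Z\times Z'$. Let $\zeta_1(z)$ and $\zeta_2(Y)$ be cutoffs near their centres, supported in $Z$ and $Z'$. With $\tilde p=\zeta_2p_+$ we define the bounded function $\rho$ by
$$\rho(Y)^4=\hbar^2+\min(|\xi'|^2,1)+\max_{z\in Z}\big(\tilde p(z,Y)+|\nabla^2_{X''}\tilde p(z,Y)|^2\big).$$

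To verify (4.1), let $R$ be the expression in parentheses on its right-hand side. For $z\in Z$ consider
$$E(\omega,V)=R^{-4}\tilde p(z,\xi_1'+R^2\omega,X_1''+RV)\ge0 .$$
The quantities $E(0,0)$, $\nabla_V^2E(0,0)$, $\nabla_V^4E$ and $\nabla_\omega^2E$ are bounded. By Taylor's formula,
$$E(0,V)+E(0,-V)\le C(1+|V|^4),\qquad E(\omega,V)+E(-\omega,V)\le2E(0,V)+C|\omega|^2 .$$
Since $E\ge0$, it is bounded for $|\omega|,|V|\le1$. By interpolation of derivatives so is $\nabla_V^2E$. This proves (4.1).

Now let $e=p$ or $e=f$, and $R=\rho(Y)$. By i) and (4.1) the function $R^{-4}(\zeta_2e)(z,\xi'+R^2\omega,X''+RV)$ is bounded for $z\in Z$ and $|\omega|,|V|\le1$. Its derivative $\partial_z^\alpha\partial_\omega^\beta\partial_V^\gamma$ is bounded if $2|\beta|+|\gamma|\ge4$. By ii) and $\hbar^2\le R^4$ it is also bounded if $|\alpha|\ge\bar d$. By interpolation all derivatives are bounded. Hence $\zeta_1\zeta_2p$ and $\zeta_1\zeta_2f$ lie in $S(\rho^4,g)$.

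By Remark 3.4 and Lemma 4.1 it suffices to show that the rescaled pairs, for $W$ near $W_0$, are regular at $W^*$. We denote them by $(p,f)$ again. They are of level $k$ on a ball around $W^*=(0,\xi'^*,0)$. We expand the terms in the definition of $\rho_W$ by Taylor's formula in $z$ around $z_W$ and use ii). After rescaling this gives a constant $c_0>0$ with
$$\hbar+|\xi'|+\sum_{|\alpha|<\bar d}\big(|\partial_z^\alpha p|+|\partial_z^\alpha\nabla_{X''}^2p|\big)\ge c_0\quad\text{at }W^*.\tag{4.8}$$

*Step 2: A new element of the ideal.* Let $0<\kappa\le c_0/2$ be small. For the indices satisfying (4.7) at $W^*$, Lemma 4.3 gives regularity. If $k=n$, this covers all indices.

For the remaining indices, (4.8) shows that $|\partial_z^\alpha\nabla_{X''}^2p(W^*)|$ is bounded below for some $\alpha$. We may assume that $\alpha$ is fixed. Unitary linear maps of $\mathbb R^{2(n-k)}=\mathbb C^{n-k}$ are symplectic and are implemented exactly by unitary operators [16, Theorem 18.5.9]. After such a map, $|\partial_z^\alpha\partial_{\xi_{k+1}}^2p(W^*)|$ is bounded below.

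As $|\xi'^*|<\kappa$, the function
$$w(X'')=(\partial_z^\alpha\partial_{\xi_{k+1}}p)(0,0,X'')$$
satisfies $|w(0)|\le C\kappa$ and $|\partial_{\xi_{k+1}}w(0)|\ge c_1$, with $c_1>0$ independent of small $\kappa$. Write $y=x_{k+1}$ and $X''=(y,\xi_{k+1},X''')$. We fix $\kappa$ so small that the implicit function theorem gives
$$w=e\cdot\big(\xi_{k+1}+\vartheta(y,X''')\big)$$
on a ball around $0$, with $e$, $1/e$ and $\vartheta$ bounded together with their derivatives. We extend $\vartheta$ to an element of $C_b^\infty$.

Let $\mathcal J$ be the ideal generated by $\hbar$, $\xi_1,\dots,\xi_k$ and all $\partial_z^\beta\partial_{\xi_{k+1}}p$ on a small ball around $W^*$. By Taylor's formula and ii),
$$w(X'')\equiv\sum_{|\beta|<\bar d}\frac{(-z)^\beta}{\beta!}\,\partial_z^{\alpha+\beta}\partial_{\xi_{k+1}}p(z,\xi',X'')$$
modulo the ideal generated by $\hbar^2,\xi_1,\dots,\xi_k$. Hence $\xi_{k+1}+\vartheta\in\mathcal J$.

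*Step 3: A canonical transformation.* We apply Lemma 3.2 in the variables $X''$, with $h=\hbar\eta$ and
$$E_s=\zeta(y)\,y\,\vartheta(sy,X'''),$$
where $\zeta\in C_c^\infty(\mathbb R)$ equals $1$ on $[-1,1]$. The variables $z,\xi'$ are smooth parameters. The flow preserves $y$. For $|y|<1$ the function $J_s=\xi_{k+1}+s\vartheta(sy,X''')$ satisfies $\partial_sJ_s+\{E_s,J_s\}_{x'',\xi''}=0$. Therefore
$$y\circ\Phi=y,\qquad(\xi_{k+1}+\vartheta)\circ\Phi=\xi_{k+1}\quad\text{for }|y|<1 .$$
Since $\Phi$ is canonical and preserves $y$, composition with $\Phi$ commutes with $\partial_{\xi_{k+1}}$. It also commutes with $\partial_z$ and $\partial_{\xi'}$.

Modulo $\hbar^2S$ we have $(p^U,f^U)\equiv(p,f)\circ\Phi$. So $(p^U,f^U)$ is of level $k$ on a ball $\Omega'$ around $W'=\Phi^{-1}W^*$. By Step 2 it satisfies iii) also for $j=k+1$.

*Step 4: A dilation.* Substitute $y=\eta\tilde y$. Then $\hbar\eta D_y=\hbar D_{\tilde y}$, so the quantization for $k$ becomes the quantization for $k+1$. Moreover $\partial_{\tilde y}^d=\eta^d\partial_y^d$ and $\eta^d\le C\hbar^2$. Thus the pair is of level $k+1$ on the preimage of $\Omega'$.

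By the induction hypothesis it is regular on the preimage of every smaller concentric ball. A cutoff near $W'$ pulls back to a cutoff near such a preimage. After shrinking $\chi$ in (3.2) to the pull-back of a cutoff near $W'$, we see that $(p^U,f^U)$ is regular at $W'$.

Finally let $\psi$ be a cutoff near $W^*$. Choose cutoffs $\chi'\prec\psi'\prec\psi\circ\Phi$ near $W'$ for which (3.2) holds, and a cutoff $\chi$ near $W^*$ with $\chi\circ\Phi\prec\chi'$. By Lemma 3.2, modulo any power of $\hbar$, the symbols $\chi^U$ and $1-\psi^U$ are supported in $\operatorname{supp}(\chi\circ\Phi)$ and $\operatorname{supp}(1-\psi\circ\Phi)$. Hence the argument of Remark 3.4 applies to $v=U^*\operatorname{Op}(\psi)u$. It gives
$$\|\operatorname{Op}(\chi)F^Nu\|\le C\|\operatorname{Op}(\chi')(U^*FU)^Nv\|+C\|u\|\le C[u]_\psi.\qquad∎$$

### 4.4 Estimates for the Semigroup in $L^2$

Let $0<\varepsilon\le1$ and let $a,b,c$ range over a bounded subset of $C_b^\infty$. Assume $\nu I\le c\le2a$ for some $\nu>0$. No constant below depends on $\nu$. With $B=b\cdot\nabla+\frac12\operatorname{div}b$ and $C_b=1+\|\operatorname{div}b\|_\infty$, the operators
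$$T=A_a+B+\Lambda^\varepsilon+C_b,\qquad R=A_c+1$$
are Markovian.

**Proposition 4.5.** *These operators satisfy (2.2).*

*Proof.* It suffices to show, for $0<s\le1$ and $v\in L^2$, that
$$\int_1^2\|(sR)^Ne^{-tsT}v\|^2\,dt\le C\|v\|^2.\tag{4.9}$$
This gives (2.2) for $s\le1$. For $s>1$ we apply the case $s=1$ to $e^{-jT}v$ and sum over $j$. We obtain $\int_s^{2s}\|R^Ne^{-tT}v\|\,dt\le Ce^{-s}\|v\|$, which again implies (2.2).

The unitary group $e^{\sigma B}$ is the pull-back of half-densities by the flow of $b$. Let $\Phi_\sigma$ be the lift of this flow to phase space. Let $p^\sigma$ and $f^\sigma$ be the Weyl symbols of $e^{\sigma B}(T-B)e^{-\sigma B}$ and $e^{\sigma B}Re^{-\sigma B}$. They are real.

We use the invariance of $OPS^m_{1,0}$ under changes of coordinates [18, Chapter 2]. Since $\partial_\sigma$ corresponds to a commutator with $B$, the symbols and all their $\sigma$-derivatives are bounded in $S^2_{1,0}$ for $|\sigma|\le3$. A symmetric second order differential operator with real coefficients has no first order term in its Weyl symbol. Hence, modulo $S^0_{1,0}$,
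$$p^\sigma\equiv(a\xi\cdot\xi+\langle\xi\rangle^\varepsilon)\circ\Phi_\sigma,\qquad f^\sigma\equiv(c\xi\cdot\xi)\circ\Phi_\sigma .$$
In particular
$$|f^\sigma|+\langle\xi\rangle^\varepsilon\le C(p^\sigma+C).\tag{4.10}$$

Choose cutoffs $\chi\prec\psi\prec\beta$ in $C_c^\infty(0,3)$, depending only on $t$, with $\chi=1$ on $[1,2]$. We use Lemma 4.1 with $k=n$, $\hbar=1$, $\rho^2=\langle\xi\rangle$, $K=\operatorname{supp}\chi$ and
$$(p,f)=s\beta(t)\,(p^{ts},f^{ts}),\qquad u(t)=\beta(t)e^{tsB}e^{-tsT}v .$$
Then $\psi Hu=0$, so (4.2) gives (4.9). It remains to check that the rescaled pairs are regular. Their parameter is $h=1/\lambda$ with $\lambda=\langle\xi_W\rangle$, and they have the form $s(\tilde p,\tilde f)$ with $\tilde p,\tilde f\in S$. We fix $d\ge8/\varepsilon$ and distinguish three cases.

*Case $s\le\lambda^{-2}$.* The operator $F_W$ is uniformly bounded, so there is nothing to prove.

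*Case $\lambda^{-2}<s\le\lambda^{-\varepsilon/2}$.* Set $\eta=s^{1/2}$ and $\hbar=h/\eta\in[h,1]$. The pair $(\tilde p,\tilde f)$, with $k=0$ and these parameters, has the same quantization and defines the same operators. We have $s^d\le\eta^d\le\lambda^{-2}\le\hbar^2$, and each $t$-derivative produces a factor $s$ near $W^*$. Together with (4.10) this shows that the pair is of level $0$ near $W^*$. Theorem 4.4 applies, and $\hbar^{-2N}\le h^{-2N}$.

*Case $s>\lambda^{-\varepsilon/2}$.* By (4.10) there is a cutoff $\chi_0$ near $W^*$ with $h^{2-\varepsilon/2}\chi_0^2\le C(s\tilde p+Ch^2)$ everywhere. By (4.4) it is a multiplier with exponent $\varepsilon/4$. Lemma 4.2 applies. ∎

### 4.5 Maximal Regularity for Smooth Coefficients

**Theorem 4.6.** *Let $1<q<\infty$ and $\varepsilon>0$. Let $a,b,c\in C_b^\infty$, where $c$ is dominated by $a\ge0$. If $u\in H^\varepsilon_q$ and $Lu\in L^q$, then $A_cu$ and $b\cdot\nabla u$ belong to $L^q$, and (1.2) holds. The constant is uniform for $a,b,c$ in bounded subsets of $C_b^\infty$.*

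*Proof.* We may assume $\varepsilon\le1$. Since $c=(c+a)-a$ and $b\cdot\nabla=L-A_a$, it suffices to estimate $A_cu$ for $0\le c\le2a$.

For $0\le\nu\le1$ let $T_\nu$ be the operator $T$ with $a+\nu I$ in place of $a$. For $\nu>0$ we apply Propositions 4.5 and 2.2 to the matrices $c+\nu I$ and $\nu I$. By density, and uniformly in $\nu$,
$$\|A_cv\|_q+\|\nu\Delta v\|_q+\|v\|_q\le C\|T_\nu v\|_q\quad\text{for }v\in H^2_q.\tag{4.11}$$
The adjoint $T_\nu^*$ arises by changing the sign of $b$. So it satisfies (4.11) in $L^{q'}$.

Let $w=T_0u\in L^q$ and $u_\nu=T_\nu^{-1}w$. For $\varphi\in\mathcal S$ and $v_\nu=(T_\nu^*)^{-1}\varphi$ we have
$$(u,\varphi)=(w,v_\nu)-(u,\nu\Delta v_\nu)=(u_\nu,\varphi)-(u,\nu\Delta v_\nu).$$
The functions $\nu\Delta v_\nu$ are bounded in $L^{q'}$ and tend to $0$ as distributions. Hence they tend to $0$ weakly in $L^{q'}$, and $u_\nu\to u$ as distributions. Now (4.11) yields $A_cu\in L^q$ and
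$$\|A_cu\|_q\le C\|w\|_q\le C\big(\|Lu\|_q+\|u\|_{H^\varepsilon_q}\big).\qquad∎$$

### 4.6 Maximal Regularity for Coefficients in Hölder Spaces

**Theorem 4.7.** *Let $1<q<\infty$, $\tau>2$, $a,c\in C^\tau$ and $b\in C^{\tau/2-1}$, where $c$ is dominated by $a\ge0$. Then (1.3) holds with $\theta=2/(\tau+2)$ for all $u\in H^2_q$.*

*Proof.* For $0<\delta\le1$ let
$$\mathcal N(u)=\delta^{-2}\|u\|_q+\delta^{\tau/2-1}\|\nabla u\|_q+\delta^\tau\|\nabla^2u\|_q .$$
The middle term is bounded by a multiple of the other two. It suffices to prove
$$\|A_cu\|_q\le C\big(\|Lu\|_q+\mathcal N(u)\big)\tag{4.12}$$
uniformly in $\delta$, since we may then choose $\delta^{\tau+2}=\|u\|_q/\|u\|_{H^2_q}$.

First let $u$ be supported in a ball of radius $\delta$, say with centre $0$. Let $\bar a,\bar c,\bar b$ be the Taylor polynomials at $0$ of the largest degrees less than $\tau$, $\tau$ and $\tau/2-1$, respectively. Fix an integer $m\ge\tau/2$ and set
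$$\omega(x)=\delta^\tau(1+|x|^2/\delta^2)^m\ge|x|^\tau,\qquad r=\delta^{1-\tau/(2m)}\in[\delta,1].$$
Let $0\le\zeta\in C_c^\infty$ be equal to $1$ on the unit ball. We define
$$a_0=\zeta(x/r)(\bar a+C_2\,\omega I),\qquad c_0=\zeta(x/r)\bar c,\qquad b_0=\zeta(x/r)\bar b .$$
For large $C_2$ the matrix $c_0$ is dominated by $a_0$. Since $\omega(ry)=(\delta^{\tau/m}+|y|^2)^m$, the functions $a_0(ry)$, $c_0(ry)$ and $rb_0(ry)$ are bounded in $C_b^\infty$. Theorem 4.6 in the variable $y$, and interpolation, give
$$\|A_{c_0}u\|_q\le C\|A_{a_0}u+b_0\cdot\nabla u\|_q+Cr^{-2}\|u\|_q^{1-\varepsilon/2}\big(\|u\|_q+\|\nabla^2u\|_q\big)^{\varepsilon/2}.$$
The last term is at most $C\delta^{\tau/m-\varepsilon(1+\tau/2)}\mathcal N(u)$. We fix $\varepsilon$ so small that this exponent is non-negative. On the support of $u$ the differences $a-a_0$ and $c-c_0$ are $O(\delta^\tau)$, their gradients are $O(\delta^{\tau-1})$, and $b-b_0=O(\delta^{\tau/2-1})$. This proves (4.12) for such $u$.

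For general $u$ we use a partition of unity $(\zeta_j)$ at scale $\delta$. We have $L(\zeta_ju)=\zeta_jLu-2\nabla\zeta_j\cdot a\nabla u+(L\zeta_j)u$. Summing the $q$-th powers of the local estimates, we get
$$\|A_cu\|_q\le C\big(\|Lu\|_q+\delta^{-1}\|a\nabla u\|_q+\mathcal N(u)\big).\tag{4.13}$$
Let $X_j=\sum_la_{jl}\partial_l$ and $c_j=X_j\otimes X_j\in C^\tau$. Then $0\le c_j\le Ca$, so (4.13) holds for $c_j$. Taylor's formula along the flow of $X_j$ gives $\|X_ju\|_q\le C(t\|X_j^2u\|_q+t^{-1}\|u\|_q)$ for $0<t\le1$. As $X_j^2=-A_{c_j}-(\operatorname{div}X_j)X_j$, the choice $t=\kappa\delta$ with small $\kappa$ yields
$$\delta^{-1}\|a\nabla u\|_q\le C\kappa\sum_j\|A_{c_j}u\|_q+C\kappa^{-1}\delta^{-2}\|u\|_q .$$
We insert (4.13) for the $c_j$ and absorb. This bounds $\delta^{-1}\|a\nabla u\|_q$ by $C(\|Lu\|_q+\mathcal N(u))$, and (4.12) follows. ∎

The remainders in both theorems are optimal:

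**Proposition 4.8.** *Let $n\ge2$, $1<q<\infty$ and $0\le\theta<2/(\tau+2)$. There is a function $0\le V\in C^\tau(\mathbb R)$ such that (1.3) fails for $L=-\partial_1^2-V(x_1)\partial_2^2$ and $A_c=-\partial_1^2$. For $\theta=0$ we can choose $V\in C_b^\infty$.*

*Proof.* Let $\zeta\prec\tilde\zeta$ be cutoffs near $0$ supported in $(-1,1)$. Set
$$w_j(y)=1+(y^2+j^{-2})^{1/2},\qquad v_j=\zeta w_j,\qquad W_j=\tilde\zeta\,w_j''/w_j\ge0 .$$
The functions $v_j$ and $-v_j''+W_jv_j=-2\zeta'w_j'-\zeta''w_j$ are uniformly bounded. On the other hand $M_j:=\|v_j''\|_q\to\infty$, because $q>1$.

For $\lambda_j\ge1$ and $\delta_j=\lambda_j^{-\theta}$ let $V_j(x_1)=(\lambda_j\delta_j)^{-2}W_j((x_1-3j)/\delta_j)$. Then $\|V_j\|_{C^\tau}\le C_j\lambda_j^{\theta(\tau+2)-2}\le2^{-j}$ for large $\lambda_j$. If $\theta=0$, we can also arrange $\|V_j\|_{C^j}\le2^{-j}$. Let $V=\sum V_j$.

We test (1.3) with $u=v_j((x_1-3j)/\delta_j)\,e^{i\lambda_jx_2}\varphi((x_2,\dots,x_n)/R)$, where $0\ne\varphi\in C_c^\infty$, and let $R\to\infty$. This gives
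$$\delta_j^{-2}M_j\le C\delta_j^{-2}+C\lambda_j^{2\theta}(1+M_j)^\theta .$$
Hence $M_j\le C+C(1+M_j)^\theta$, a contradiction. ∎

## 5 Characterization of Subelliptic Operators

We now combine Theorem 4.6 with the following result of Fefferman and Phong [11]. It is stated there for compact manifolds. The present form follows because both conditions are local and hold where the operator is elliptic.

**Theorem 5.1.** *Let $\tilde a\ge0$ be a $C_b^\infty$ matrix function on $\mathcal M=\mathbb R^n\times(\mathbb R/\pi\mathbb Z)$ which is uniformly positive outside a compact set. Let $0<s\le2$ and $\mathcal E(U)=\int\tilde a\nabla U\cdot\nabla\bar U$. Then*
$$\|U\|^2_{H_2^{s/2}}\le C\big(\mathcal E(U)+\|U\|^2\big)\quad\text{for all }U\in C_c^\infty(\mathcal M)\tag{5.1}$$
*if and only if $d_{\tilde a,0}(X,X')\le C|X-X'|^{s/2}$ for small $|X-X'|$.*

**Theorem 5.2.** *Let $a,b\in C_b^\infty$, where $a\ge0$ is uniformly positive outside a compact set, and let $0<s\le2$. The following statements are equivalent:*

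*i) Estimate (1.4) holds on $\mathcal S$ for some $1<q<\infty$.*

*ii) Estimate (1.4) holds on $\mathcal S$ for every $1<q<\infty$.*

*iii) Condition (1.5) holds.*

*Proof.* We encode the drift by an additional variable $y$ with dual variable $\xi_0$. Let $\tilde a$ be the matrix of the form
$$\xi_0^2+a\xi\cdot\xi+\sin^2y\,(b\cdot\xi)^2 .$$
An admissible curve with parameter $\varrho$ starting at $(x,0)$ stays in $|y|\le\varrho$. Hence $d_{a,b}(x,x')\le d_{\tilde a,0}((x,0),(x',0))$. Conversely, for small $\varrho$ we can reach a height with $|\sin y|\ge\varrho$ by changing $y$ by at most $2\varrho$, follow there a curve from Definition 1.1, and return. So $d_{\tilde a,0}((x,y),(x',y'))\le5d_{a,b}(x,x')+|y-y'|$ if the right-hand side is small. By Theorem 5.1, iii) is equivalent to (5.1).

Let $\sum_{j\ge0}\varphi_j(\xi)^2=1$ be a real dyadic partition of unity and $\Delta_j=\varphi_j(D_x)$. For $0<\nu\le1$ let $A=A_{a+\nu I}$ and $T=A+b\cdot\nabla+C_b$. Then $T$ is Markovian. All constants will be independent of $\nu$.

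*Proof that (5.1) implies ii).* We insert $U=\zeta(y/\sqrt t)v(x)$, with $0\ne\zeta\in C_c^\infty(-1,1)$ and $0<t\le1$. Using Theorem 4.6 with $q=2$ and $\varepsilon=s/2$, we get
$$\|v\|^2_{H_2^{s/2}}\le C\big(t^{-1}\|v\|^2+t\|Av\|^2+t\|b\cdot\nabla v\|^2\big)\le C\big(t^{-1}\|v\|^2+t\|Tv\|^2+t\|v\|_{H_2^{s/2}}^2\big).$$
Take $v=\Delta_ju$ and $t=M2^{-js}$ with a large constant $M$. For all large $j$ this gives
$$2^{js}\|\Delta_ju\|\le C\|T\Delta_ju\|.\tag{5.2}$$

Let $\Xi_l=(\langle\xi\rangle^{-1}\partial_{x_l}a\,\xi\cdot\xi)^w$. By (2.1) and Theorem 3.1 we have $\|\Xi_lv\|^2\le C\operatorname{Re}(Tv,v)+C\|v\|^2$. If $m(\xi)$ is a scalar or $\ell^2$-valued symbol of order $r$, the calculus gives
$$\|[T,m(D)]u\|\le C\sum_l\|\Xi_l\Lambda^ru\|+C\|u\|_{H_2^r}.$$
For $m=\langle\xi\rangle^r$ and $v=\Lambda^ru$ these two inequalities imply $\|\Xi_l\Lambda^ru\|\le C(\|Tu\|_{H_2^r}+\|u\|_{H_2^r})$. The choice $m=(2^{jr}\varphi_j)_j$ and (5.2) then yield
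$$\|u\|_{H_2^{r+s}}\le C_r\big(\|Tu\|_{H_2^r}+\|u\|_{H_2^r}\big)\quad\text{for all }r.$$
By iteration and $\|T^{-1}\|\le1$ we obtain $\|\Lambda^{Ns}u\|\le C_N\|T^Nu\|$ on $\bigcap_r H^r_2$. Since $\|(tT)^NG(tT)\|\le\|\phi^{(N)}\|_1$, condition (2.2) holds with $R=\Lambda^s$. Proposition 2.2 and $\nu\to0$ give ii).

*Proof that i) implies (5.1).* Theorem 4.6, applied to $a+\nu I$ and $c=\nu I$, gives $\|\nu\Delta u\|_q\le C(\|Tu\|_q+\|u\|_{H_q^{s/2}})$. With i) and interpolation we get $\|u\|_{H^s_q}\le C\|Tu\|_q$.

Let $\tilde\Delta_j$ be a dyadic cutoff with $\tilde\Delta_j\Delta_j=\Delta_j$, and let $t=M2^{-js}$. The operator $\tilde\Delta_j(1+tT)^{-1}$ has norm at most $C/M$ on $L^q$ and at most $C$ on $L^{q'}$. By interpolation we can fix $M$ so that its norm on $L^2$ is at most $1/2$.

For $w=\Delta_ju$ and $v=w-(1+tT)^{-1}w$ we then have $\|w\|\le2\|v\|$. Testing the equation $(1+tT)v=tTw$ with $v$ gives
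$$\|v\|^2\le Ct(Aw,w)+Ct^2\|b\cdot\nabla w\|^2+Ct^2\|w\|^2 .$$
For large $j$ the last term can be absorbed. Letting $\nu\to0$, we obtain
$$2^{js}\|w\|^2\le C\big((A_aw,w)+2^{-js}\|b\cdot\nabla w\|^2\big).$$
We apply this to $w=\Delta_jU(\cdot,y)$ where $\sin^2y\ge2^{-js}$, and use Poincaré's inequality in $y$ on the remaining interval. This gives $2^{js}\|\Delta_jU\|^2\le C\mathcal E(\Delta_jU)$ for large $j$.

For $e\in S^2_{1,0}$ the operator $\sum_j\Delta_je^w\Delta_j-e^w$ is bounded on $L^2$ by Theorem 3.1, since the first order terms cancel. Hence $\sum_j\mathcal E(\Delta_jU)\le\mathcal E(U)+C\|U\|^2$. Together with $\|\partial_yU\|^2\le\mathcal E(U)$ this proves (5.1). As ii) trivially implies i), the proof is complete. ∎

## References

[1] H. Abels, C. Pfeuffer, *Characterization of non-smooth pseudodifferential operators*, arXiv preprint, December 2015.

[2] H. Abels, C. Pfeuffer, *Spectral invariance of non-smooth pseudodifferential operators*, arXiv:1512.08795.

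[3] R. Beals, *Characterization of pseudodifferential operators and applications*, Duke Math. J. 44 (1977), 45–57.

[4] M. Bramanti, M. Zhu, *$L^p$ and Schauder estimates for nonvariational operators structured on Hörmander vector fields with drift*, arXiv:1103.5116.

[5] R. R. Coifman, G. Weiss, *Transference Methods in Analysis*, CBMS 31, Amer. Math. Soc., 1977.

[6] W. Deng, *Structure constants of the Weyl calculus*, arXiv:1109.4793.

[7] J. Duoandikoetxea, J. L. Rubio de Francia, *Maximal and singular integral operators via Fourier transform estimates*, Invent. Math. 84 (1986), 541–561.

[8] C. Fefferman, *The uncertainty principle*, Bull. Amer. Math. Soc. 9 (1983), 129–206.

[9] C. Fefferman, D. H. Phong, *On positivity of pseudo-differential operators*, Proc. Nat. Acad. Sci. USA 75 (1978), 4673–4674.

[10] C. Fefferman, D. H. Phong, *The uncertainty principle and sharp Gårding inequalities*, Comm. Pure Appl. Math. 34 (1981), 285–331.

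[11] C. Fefferman, D. H. Phong, *Subelliptic eigenvalue problems*, Conference on Harmonic Analysis in Honor of Antoni Zygmund, Wadsworth, 1983, 590–606.

[12] C. Fefferman, A. Sánchez-Calle, *Fundamental solutions for second order subelliptic operators*, Ann. of Math. 124 (1986), 247–272.

[13] G. Fendler, *Dilations of one parameter semigroups of positive contractions on $L^p$ spaces*, Canad. J. Math. 49 (1997), 736–748.

[14] F. Hérau, *Fefferman's SAK principle in one dimension*, Ann. Inst. Fourier 50 (2000), 1229–1264.

[15] L. Hörmander, *Hypoelliptic second order differential equations*, Acta Math. 119 (1967), 147–171.

[16] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[17] J. J. Kohn, *Pseudo-differential operators and hypoellipticity*, Proc. Sympos. Pure Math. 23 (1973), 61–69.

[18] H. Kumano-go, *Pseudo-Differential Operators*, MIT Press, 1981.

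[19] L. Maniccia, M. Mughetti, *SAK principle for a class of Grushin-type operators*, Rev. Mat. Iberoam. 22 (2006), 259–286.

[20] L. Maniccia, M. Mughetti, *A priori estimates for second order operators with symplectic characteristic manifold*, Trans. Amer. Math. Soc. 359 (2007), 5193–5206.

[21] S. Mustapha, *Principe d'incertitude SAK de Fefferman*, C. R. Math. 342 (2006), 11–15.

[22] O. A. Oleinik, E. V. Radkevich, *Second Order Equations with Nonnegative Characteristic Form*, Plenum Press, 1973.

[23] L. P. Rothschild, E. M. Stein, *Hypoelliptic differential operators and nilpotent groups*, Acta Math. 137 (1976), 247–320.

[24] J. Ueberberg, *Zur Spektralinvarianz von Algebren von Pseudodifferentialoperatoren in der $L^p$-Theorie*, Manuscripta Math. 61 (1988), 459–475.

[25] M. Zworski, *Semiclassical Analysis*, Amer. Math. Soc., 2012.
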